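\documentclass[10pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathsf{E}}
\newcommand{\var}{\mathop{\sf Var}}
\newcommand{\KL}{\mathop{\rm KL}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\head}[1]{\smallskip\noindent{\bf #1:}}
\renewcommand{\thesection}{\arabic{section}}
\renewcommand{\thesectiondis}{\arabic{section}}
\renewcommand{\thesubsection}{\thesection.\arabic{subsection}}
\renewcommand{\thesubsectiondis}{\thesection.\arabic{subsection}}

\begin{document}

\title{HIP Counters and Their Limits:\\ Memory and Variance Beyond Linearizable Sketches}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Historic Inverse Probability (HIP) estimators [Cohen 2014, Ting 2014] underlie the most accurate known distinct counters. Counters are compared by the product of their size in bits and their relative variance. The smallest known products are $1.63$ with HIP and $1.98$ for mergeable sketches that are queried without their history. Both were proved optimal for the class of linearizable sketches and were suggested to be optimal in general [Pettie and Wang 2021; Pettie, Wang, and Yin 2021].

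We present a HIP counter with product $1.57$, so $1.63$ is not optimal. The counter is not mergeable, and we show that this is necessary: the constants $1.63$ and $1.98$ are exactly optimal over \emph{all} mergeable sketches, with no linearizability assumption. Every sketch that ignores duplicates has product at least $\pi^2/(12\ln 2)>1.186$.

For bottom-$k$ all-distances sketches, we extend the variance lower bound of Cohen from linear estimators to arbitrary unbiased estimators, at every cardinality.
\end{abstract}

\section{Introduction}

Estimating the number $n$ of distinct elements from a small summary is a basic task in the analysis of streams and graphs. In a stream, the summary is typically a MinHash sketch such as PCSA \cite{FM85} or HyperLogLog \cite{HLL}. In a graph, the all-distances sketch (ADS) of a node \cite{Cohen97} records how a MinHash sketch evolves as nodes are added by increasing distance.

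The HIP estimator of Cohen \cite{Cohen15}, found independently by Ting \cite{Ting14}, makes use of this evolution. Whenever the sketch changes, the estimate grows by the inverse of the probability that a new element would have changed it. The main theorem of \cite{Cohen15} bounds the coefficient of variation (CV) of HIP on a bottom-$k$ ADS by $1/\sqrt{2(k-1)}$. It is accompanied by an asymptotic lower bound of $1/\sqrt{2k}$ for estimators that are linear, nonnegative, and unbiased.

The parameter $k$ has different costs in different sketches, so later work measures the \emph{memory-variance product} (MVP), which is the number of bits times the squared CV. Lang \cite{Lang17} found experimentally that compressed PCSA does very well by this measure. Its exact performance is given by the constants
\[
H_0=\frac1{\ln2}+\sum_{j\ge1}\frac{\log_2(1+1/j)}{j}=3.2572\ldots,\qquad I_0=\frac{\pi^2}6\ .
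\]
Pettie and Wang \cite{PW21} obtained MVP $H_0/I_0\approx1.98$ with a maximum likelihood estimator (``Fishmonger''). Pettie, Wang, and Yin \cite{PWY21} obtained $H_0/2\approx1.63$ with HIP (``Martingale Fishmonger''), which is the best value known.

Both papers prove matching lower bounds for \emph{linearizable} sketches. These are mergeable sketches whose cells can be ordered so that the status of a cell depends only on whether it was hit and on the status of earlier cells. Both papers offer this as evidence of optimality without the restriction, and \cite{PWY21} asks whether a non-linearizable sketch can ever help. Recent bounds for mergeable sketches of fixed capacity \cite{JWY26} also assume linearizability.

We remove the assumption and find that the answer depends on mergeability. Our results are summarized in Table~\ref{tab:results} and outlined below.

\begin{table}[h]
\centering
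\caption{Limiting memory-variance products. Starred bounds applied only to linearizable sketches.\label{tab:results}}
\begin{tabular}{l|cc|cc}
 & \multicolumn{2}{c|}{lower bound} & \multicolumn{2}{c}{upper bound}\\
 & previous & here & previous & here\\ \hline
mergeable, estimator sees the state & $H_0/I_0{}^{*}$ \cite{PW21} & $H_0/I_0$ & $H_0/I_0$ \cite{PW21} & \\
mergeable, estimator sees the history & $H_0/2^{*}$ \cite{PWY21} & $H_0/2$ & $H_0/2$ \cite{PWY21} & \\
duplicate-insensitive & $\Omega(1)$ \cite{IW03} & $1.186$ & $1.63$ \cite{PWY21} & $1.57$
\end{tabular}
\end{table}

\head{Arbitrary estimators on an ADS}
In Section~\ref{sec:ads} we show that every unbiased estimator on a bottom-$k$ ADS has variance at least $(n-k)(n-k-1)/(2k)$. No linearity or sign condition is needed. The optimality result for HIP in \cite[Section 5.1]{PWY21} uses an unbiasedness assumption that makes the error a martingale. We only use unbiasedness at the two cardinalities $n-1$ and $n$.

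\head{A more accurate HIP counter}
In Section~\ref{sec:split} we construct a counter that uses $b$ bits in the worst case and has relative mean square error at most $1.57/b$ at large cardinalities. PCSA pays for its small cells long before they become useful. Our counter starts with large cells and later splits those that have not been hit. As in the S-Bitmap \cite{CCSN11}, the update rule depends on how full the sketch is.

\head{Tight bounds for mergeable sketches}
In Section~\ref{sec:lower} we prove that no mergeable sketch has MVP below $H_0/I_0$. This confirms the hypothesis of \cite{PW21}. When the estimator is also given the entire history at no charge, no mergeable sketch has MVP below $H_0/2$. The bounds allow biased estimators and variable-length encodings.

The proofs in \cite{PW21,PWY21} expose the cells in a fixed order, which is why they need linearizability. We expose the stream in time order instead. This bounds both the entropy and the Fisher information in terms of one function per hash value: the probability that the value can still change the sketch at time $t$. Mergeability makes this function submultiplicative, and we show that under this constraint the exponential function of PCSA is optimal.

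\head{A bound without mergeability}
The same approach gives MVP at least $\pi^2/(12\ln2)$ for all sketches that ignore duplicates. We do not determine the optimal constant for this larger class.

\smallskip
Several of our tools are classical. Interpolation along a Markov semigroup is standard \cite{BGL14}, and related variance lower bounds for Poisson functionals appear in \cite{ST22}. Submultiplicative survival functions are the ``new better than used'' laws of reliability theory \cite{BP75}. Charging an online data structure for the sets that it accepts at intermediate times goes back to the filter lower bound of Lovett and Porat \cite{LP13}.

\section{Sketches and free regions}\label{sec:model}

We work in the random oracle model. Distinct elements have independent hash values in a probability space $(\Omega,\mu)$, and the hash function is not counted as memory. A \emph{sketch} has a finite set of states, all reachable from an initial state $s_0$. An element with hash value $x$ takes state $s$ to state $s\cdot x$.

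A sketch is \emph{duplicate-insensitive} if a hash value that occurred earlier in the stream never changes the state. It is \emph{mergeable} if the state depends only on the set of hash values seen. Mergeable sketches are duplicate-insensitive.

The \emph{free region} of a state is $F(s)=\{x\mid s\cdot x\ne s\}$. A sketch is duplicate-insensitive if and only if, for all $s$ and $x$,
\begin{equation}\label{eq:free}
x\notin F(s\cdot x)\qquad\text{and}\qquad F(s\cdot x)\subseteq F(s)\ .
\end{equation}
Sufficiency and the necessity of the first condition are immediate. For the second, let $y\notin F(s)$ and append $y$ and then $x$ to a stream that leads to $s$. The new stream contains $y$ and leads to $s\cdot x$, so $y\notin F(s\cdot x)$. These are the rules of the area-cutting and dartboard models \cite{Ting14,PW21}.

The \emph{history} of a duplicate-insensitive sketch is the sequence of different states visited so far. By \eqref{eq:free} no state is revisited. The history is therefore itself a duplicate-insensitive sketch, with the same free region. The HIP estimate is a function of the history: it increases by $1/\mu(F(s))$ when the sketch leaves state $s$. If a new element finds a free region of measure $\tau>0$, then the increase has mean $1$ and variance $1/\tau-1$.

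A sketch \emph{uses $b$ bits} if there is a prefix code for its states such that, for every $n$, the state after $n$ distinct elements has expected code length at most $b$. This includes all sketches with at most $2^b$ states. An estimator $\hat n$ is \emph{$\varepsilon$-accurate on $[n_0,N]$} if $\E[(\hat n-n)^2]\le\varepsilon^2n^2$ whenever the number $n$ of distinct elements is in $[n_0,N]$. The MVP is $b\varepsilon^2$.

We measure entropy in nats and write $h(q)=-q\ln q-(1-q)\ln(1-q)$. Let
\[
\psi(z)=-\ln(1-e^{-z})=\sum_{j\ge1}\frac{e^{-jz}}j\ .
\]
The substitution $y=e^{-u}$ and termwise integration give, respectively,
\begin{equation}\label{eq:C}
h(e^{-t})=\int_0^te^{-u}\psi(t-u)\,du\ ,\qquad
C:=\int_0^\infty h(e^{-t})\frac{dt}t=1+\sum_{j\ge1}\frac{\ln(1+1/j)}j\ .
\end{equation}
Thus $C=H_0\ln2=2.25774\ldots$

\section{Estimators on all-distances sketches}\label{sec:ads}

List the nodes by increasing distance from a source and give them independent $U[0,1]$ ranks. The bottom-$k$ ADS includes node $i$ when its rank is below $\tau_i$, the $k$th smallest rank among the first $i-1$ nodes. For $i\le k$ we set $\tau_i=1$. Let $L_n$ be the list of ranks of the included nodes among the first $n$.

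We consider all estimators of the form $f(L_n)$. Like HIP and the basic estimators of \cite{Cohen15}, they use distances only to order and select the entries. The first part of the following theorem is a direct application of the variance formula for HIP \cite{Ting14,PWY21}, and we include it for comparison.

\begin{theorem}\label{thm:ads}
Let $n>k\ge2$. The HIP estimate has variance $\frac{(n-k)(n-k+1)}{2(k-1)}$. Every estimator with $\E[f(L_{n-1})]=n-1$ and $\E[f(L_n)]=n$ satisfies
\[
\var[f(L_n)]\ge\frac{(n-k)(n-k-1)}{2k}\ .
\]
\end{theorem}

\begin{proof}
For $i>k$ the threshold $\tau_i$ has distribution $\mathrm{Beta}(k,i-k)$. Hence $\E[1/\tau_i-1]=(i-k)/(k-1)$, and summing over $i$ gives the variance of HIP. For $i\ge k+2$ we also have $\E[\tau_i/(1-\tau_i)]=k/(i-k-1)$.

We may assume that $f(L_n)$ has finite variance. The lists form a time-homogeneous Markov chain. Let $f_i(L)$ be the expectation of $f$ after $n-i$ steps from $L$, and put
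\[
Y_i=f_i(L_i)-f_i(L_{i-1})\ ,\qquad y_i=\E[Y_i\mid L_{i-1}]\ .
\]
The martingale $f_i(L_i)$ ends at $f(L_n)$ and has increments $Y_i-y_i$. Moreover, $\E[y_i]=\E[f(L_n)]-\E[f(L_{n-1})]=1$.

Given $L_{i-1}$, the variable $Y_i$ vanishes outside an event of probability $\tau_i$, so $\E[Y_i^2\mid L_{i-1}]\ge y_i^2/\tau_i$. For $i\ge k+2$, Cauchy--Schwarz gives
\[
\E[(Y_i-y_i)^2]\ge\E\Big[y_i^2\,\frac{1-\tau_i}{\tau_i}\Big]\ge\frac{\E[y_i]^2}{\E[\tau_i/(1-\tau_i)]}=\frac{i-k-1}k\ .
\]
The bound follows by summing over $i$.
\end{proof}

There is thus little to gain from a different estimator, and we turn to the design of the sketch.

\section{A HIP counter with split cells}\label{sec:split}

\begin{theorem}\label{thm:upper}
There is a constant $K$ such that for every sufficiently large integer $b$ there is a duplicate-insensitive sketch with at most $2^b$ states, including its HIP counter $\hat n$, for which
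\[
\E[(\hat n-n)^2]\le\frac{1.57}{b}\,n^2\qquad\text{for all } Kb\le n\le2^{\sqrt b}\ .
\]
\end{theorem}

\subsection{The sketch}

Let $N=\lfloor2^{\sqrt b}\rfloor$. The parameters are a small constant $\eta>0$ and a multiple $M$ of $20$, which will be $\Theta(b)$. A hash value consists of a uniform point in $[0,1]$ and an independent uniform number that is used for rounding.

We mark off disjoint \emph{blocks} in $[0,1]$, of measures $A_i=(1-e^{-\eta})e^{-\eta i}$ for $0\le i\le i_{\max}=O(\log N)$. Points outside the blocks are ignored. Each block consists of $M$ equal \emph{coarse cells}, and each coarse cell consists of $100$ equal \emph{fine cells}. A block goes through three phases.

\begin{enumerate}
\item Initially all coarse cells are free. A point that lands in a free coarse cell occupies that cell.
\item When $M/20$ coarse cells remain free, we store this set and split its cells, obtaining $5M$ free fine cells. From now on a point occupies only the fine cell in which it lands.
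\item When $M/20$ fine cells remain free, the block is \emph{retired}. All of it is declared occupied and its data is erased.
\end{enumerate}

An \emph{update} occurs when a point lands in a free cell. If the total free measure just before the update is $\tau$, we add $1/\tau$ to the counter $\hat n$, after unbiased random rounding to an adjacent integer. The counter is capped at $N$. Splitting leaves the free region unchanged, so \eqref{eq:free} holds.

We encode a block by its number of updates, followed by the indices of the one or two subsets that describe it among all subsets of the same sizes. If an update would make the whole encoding longer than $b-1$ bits, the sketch moves to an absorbing state with estimate $0$. There are therefore at most $2^b$ states. We ignore this overflow rule until the proof of Theorem~\ref{thm:upper}.

\subsection{Memory and free measure}

Let $\alpha=\ln20$ and $\omega=\alpha+100\ln100$. When its coarse cells have received $z$ points on average, a block has free fraction about $G(z)$ and takes about $M\ell(z)$ nats, where
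\[
\big(G(z),\ \ell(z)\big)=\begin{cases}
\big(e^{-z},\ \ h(e^{-z})\big)&0\le z<\alpha\\[2pt]
\big(\tfrac1{20}e^{-(z-\alpha)/100},\ \ h(\tfrac1{20})+5h(e^{-(z-\alpha)/100})\big)&\alpha\le z<\omega\\[2pt]
(0,\ 0)&z\ge\omega\ .
\end{cases}
\]
We have $\int_0^\infty G=0.95+4.95=5.9$, and a block is retired after exactly $5.9M$ updates. The corresponding integral for memory is bounded in the Appendix.

\begin{lemma}\label{lem:gamma}
$\Gamma:=\int_0^\infty\ell(z)\,dz/z\le12.83$. Consequently $\Gamma/(2\cdot5.9\ln2)<1.569$.
\end{lemma}

We next show that these two integrals govern the whole sketch.

\begin{lemma}\label{lem:good}
For every $\delta\in(0,1)$ there are constants $\eta$ and $K_0$ with the following property. If $\log N=O(\sqrt M)$, then for a suitable $i_{\max}=O(\log N)$, with probability $1-e^{-\Omega(M)}$, for all $n\le N$:
\begin{itemize}
\item[(a)] the encoding of the blocks after $n$ distinct elements takes at most $(\Gamma+\delta)M/\eta$ nats;
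\item[(b)] if $n\ge K_0M$, the free measure is at least $(5.9-\delta)M/(\eta n)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $z_*=(\delta/45)^2$. We will choose a small $\theta\in(0,1)$ and then a small $\eta\in(0,1)$. Put $z_i=nA_i/M$, and let $i_{\max}$ be the first index with $NA_i/M\le z_*$.

For $0\le j\le5.9M$ define $\zeta_j\in[0,\omega]$ by $\int_0^{\zeta_j}G=j/M$. After $j$ updates, the free fraction of a block is exactly $G(\zeta_j)$. Since $\binom m{qm}\le e^{mh(q)}$, the block has at most $e^{M\ell(\zeta_j)}$ possible configurations.

Let $T_{ij}$ be the index of the distinct element that causes update $j$ of block $i$. Then $(A_i/M)T_{ij}$ is a sum of $j$ independent scaled geometric variables, with means $1/(MG(\zeta_r))\le2000/M$ for $0\le r<j$. Because $1/G$ is monotone and bounded on $[0,\omega)$, these means add up to $\zeta_j+O(1/M)$, and also $\zeta_{j+1}-\zeta_j=O(1/M)$. By Bernstein's inequality and a union bound, with probability $1-e^{-\Omega(M)}$,
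\[
|(A_i/M)T_{ij}-\zeta_j|\le\theta/2\qquad\text{for all }i,j\ .
\]
Assume this event, and suppose that block $i$ has had $j$ updates after $n$ elements. Then $\zeta_j\le z_i+\theta$, and $\zeta_j\ge z_i-\theta$ unless the block is retired. So its free fraction is at least $G(z_i+\theta)$, and its configuration takes at most $M\ell_\theta(z_i)$ nats, where $\ell_\theta(z)=\sup_{|z'-z|\le\theta}\ell(z')$.

The numbers $\ln z_i$ are spaced $\eta$ apart. The functions $G$ and $\ell$ are bounded, piecewise continuous, and zero beyond $\omega$. Comparing Riemann sums in $\ln z$ with their integrals, we can choose $\theta$ and $\eta$ so that, for all $n\le N$,
\[
\eta\sum_{z_i\ge z_*}\ell_\theta(z_i)\le\Gamma+\frac\delta3\ ,\qquad
\eta\sum_{z_i\ge z_*}z_iG(z_i+\theta)\ge5.9-z_*-\frac\delta2\quad\text{if }z_0\ge\omega\ .
\]
Since $A_i=z_iM/n$, the second inequality gives (b) with $K_0=\omega/A_0$.

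For (a) it remains to bound the blocks with $z_i<z_*$. All sums below are over these blocks, which are in their first phase because $z_*+\theta<\alpha$. Let $Y_i$ be the number of elements in block $i$. The block has had $j\le Y_i$ updates, and $\binom Mjz_i^j\le e^{Mz_i}$. Its configuration therefore takes at most $Y_i\ln(1/z_i)+Mz_i$ nats. Let $Q=3\sqrt{z_*}/\eta$, so that $\sum z_i\le\sum\sqrt{z_i}\le Q$. We have
\[
\E\Big[\exp\Big(\tfrac12\sum Y_i\ln(1/z_i)\Big)\Big]\le\Big(1+\sum A_iz_i^{-1/2}\Big)^n\le e^{MQ}\ .
\]
By Markov's inequality, these blocks take at most $5MQ=\delta M/(3\eta)$ nats, except with probability $e^{-MQ}$. We take a union bound over $n\le N$. Finally, the update counts and the rounding of code lengths add $O(i_{\max}\log M)=o(M)$ bits.
\end{proof}

\subsection{Variance}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By Lemma~\ref{lem:gamma} we can fix $\delta$ with $(\Gamma+2\delta)/(2(5.9-\delta)\ln2)<1.569$. Take $\eta$ and $K_0$ from Lemma~\ref{lem:good}, and let $M$ be the largest multiple of $20$ with $(\Gamma+2\delta)M/\eta\le b\ln2$. The counter takes $O(\sqrt b)$ bits. So on the event of Lemma~\ref{lem:good} there is no overflow during the first $N$ elements. On this event, since the free region only shrinks, its measure after $i\le N$ elements is at least
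\[
q_i=\frac{(5.9-\delta)M}{\eta\max\{i,\lceil K_0M\rceil\}}\ .
\]

Let $c_i$ be the counter with no cap and no overflow rule. Stop the process $c_i-i$ when the free measure first falls below $q_i$. The stopped process is a martingale. Rounding adds at most $1/4$ to the variance of an increment, so increment $i+1$ has variance at most $1/q_i$. On the event of Lemma~\ref{lem:good} the process is not stopped and $|\hat n-n|\le|c_n-n|$. Outside this event, $|\hat n-n|\le N$. Hence
\[
\E[(\hat n-n)^2]\le\sum_{i<n}\frac1{q_i}+N^2e^{-\Omega(M)}\le\frac{\eta\,n^2}{2(5.9-\delta)M}+O(M)\le(1.569+o(1))\frac{n^2}b+O(b)\ .
\]
This is at most $1.57n^2/b$ when $n\ge Kb$ and $K$ and $b$ are large.
\end{proof}

\section{Lower bounds on memory and variance}\label{sec:lower}

Our goal in this section is the following theorem.

\begin{theorem}\label{thm:lower}
Consider a sequence of sketches that use $b$ bits, with estimators that are $\varepsilon$-accurate on $[n_0,N]$, where $\varepsilon\to0$, $n_0\ge\varepsilon^{-2}$, and $N/n_0\to\infty$. Then $\liminf b\varepsilon^2$ is at least
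\begin{itemize}
\item[(i)] $\pi^2/(12\ln2)$ if the sketches are duplicate-insensitive and the estimators are functions of the history;
\item[(ii)] $H_0/2$ if the sketches are mergeable and the estimators are functions of the history;
\item[(iii)] $H_0/I_0$ if the sketches are mergeable and the estimators are functions of the state.
\end{itemize}
\end{theorem}

Only the current state is counted in $b$. The constants in (ii) and (iii) are attained by compressed PCSA \cite{PW21,PWY21}. The counter of Theorem~\ref{thm:upper} meets the conditions on $\varepsilon$, $n_0$, and $N$, so it is strictly better than every estimator on every mergeable sketch.

\subsection{Entropy and Fisher information}

Fix a duplicate-insensitive sketch. We identify hash values that act in the same way on all states and discard classes of measure zero. Then $\Omega$ is finite, with probabilities $\mu_x>0$.

Let distinct elements arrive as a Poisson process of rate $1$, and let $S(t)$ be the state at time $t$. This is a finite Markov chain with generator $\mathcal L=\sum_x\mu_x\Delta_x$, where $\Delta_xf(s)=f(s\cdot x)-f(s)$, and semigroup $P_t=e^{t\mathcal L}$.

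Let $H(t)$ be the entropy of $S(t)$ and let $\bar H=\sup_tH(t)$. Let $J(t)$ be $t^2$ times the Fisher information of $S(t)$ about $t$. Equivalently, $J(t)$ is the smallest number for which the Cram\'er--Rao inequality
\begin{equation}\label{eq:CR}
t^2\Big(\frac d{dt}\E[f(S(t))]\Big)^2\le J(t)\,\var[f(S(t))]
\end{equation}
holds for all $f$. We write $J^*(t)$ for the same quantity computed for the history.

From now on $x$ ranges over $F(s_0)$, since other values never change the state. Define
\[
G_x(t)=\Pr[x\in F(S(t))]\ ,\qquad p(t)=\sum_x\mu_xG_x(t)\ .
\]
By \eqref{eq:free}, $G_x$ is non-increasing and $e^{-t}\le G_x(t)\le e^{-\mu_xt}$. For any non-increasing $G:(0,\infty)\to[0,1]$, let
\[
\phi_G(t)=\int_0^tG(u)\ln\frac1{1-G(t)/G(u)}\,du\ ,\qquad
j_G(t)=t^2\Big/\int_0^t\frac{du}{G(u)}\ .
\]
Infinite integrals are allowed, and the first integrand is $0$ where $G(u)=0$. Note that
\begin{equation}\label{eq:jbound}
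j_G(t)\le t\qquad\text{and}\qquad j_G(t)\le2t\,G(t/2)\ .
\end{equation}

We first bound the entropy from below.

\begin{lemma}\label{lem:entropy}
$H(t)\ge\sum_x\mu_x\phi_{G_x}(t)\ge\phi_p(t)\ge t\,p(t)$.
\end{lemma}

\begin{proof}
Fix $t$. Let $\nu_u^s$ be the law of $S(t)$ given $S(u)=s$, and let $\mathcal H(u)$ be the conditional entropy of $S(t)$ given $S(u)$. Then $\mathcal H$ is continuous, $\mathcal H(0)=H(t)$, and $\mathcal H(t)=0$. The backward equation reads $\partial_u\nu_u^s=-\sum_x\mu_x(\nu_u^{s\cdot x}-\nu_u^s)$. Together with the forward equation for $S(u)$, it gives, for $0<u<t$,
\[
-\mathcal H'(u)=\sum_x\mu_x\,\E\Big[\KL\big(\nu_u^{S(u)\cdot x}\,\big\|\,\nu_u^{S(u)}\big)\Big]\ ,
\]
where $\KL$ denotes relative entropy.

Let $r_x(s)=\Pr[x\in F(S(t))\mid S(u)=s]$. The event that $x$ is not free at time $t$ has probability $1-r_x(s)$ under $\nu_u^s$. By \eqref{eq:free} it has probability $1$ under $\nu_u^{s\cdot x}$. So the relative entropy is at least $-\ln(1-r_x(s))$.

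The event $x\in F(S(u))$ has probability $G_x(u)$, and on this event $r_x(S(u))$ has conditional mean $G_x(t)/G_x(u)$. We apply Jensen's inequality to the convex function $-\ln(1-r)$ and integrate over $u$ to obtain the first inequality. The second is Jensen's inequality with weights $\mu_xG_x(u)$. The third follows from $-\ln(1-r)\ge r$.
\end{proof}

The next lemma is a continuous-time version of the argument in Theorem~\ref{thm:ads}. For mergeable sketches it applies to each hash value separately.

\begin{lemma}\label{lem:fisher}
$J^*(t)\le j_p(t)$. If the sketch is mergeable, then also $J(t)\le\sum_x\mu_xj_{G_x}(t)$.
\end{lemma}

\begin{proof}
Fix $t$ and a function $f$ on states, and let $f_u=P_{t-u}f$. Differentiating $\E[f_u(S(u))^2]$ in $u$ gives
\[
\var[f(S(t))]=\int_0^t\sum_x\mu_x\,\E\big[(\Delta_xf_u)(S(u))^2\big]\,du\ .
\]
Put $a_x(u)=\E[(\Delta_xf_u)(S(u))]=(P_u\Delta_xP_{t-u}f)(s_0)$. The function $\Delta_xf_u$ vanishes at states where $x$ is not free, so by Cauchy--Schwarz,
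\begin{equation}\label{eq:var}
\var[f(S(t))]\ge\int_0^t\sum_x\mu_x\frac{a_x(u)^2}{G_x(u)}\,du\ .
\end{equation}
For every $u\in[0,t]$ we have
\[
D:=\frac d{dt}\E[f(S(t))]=(P_u\mathcal LP_{t-u}f)(s_0)=\sum_x\mu_xa_x(u)\ .
\]
Hence the integrand in \eqref{eq:var} is at least $D^2/p(u)$, which shows that $J\le j_p$. The history is a duplicate-insensitive sketch with the same function $p$, so $J^*\le j_p$ as well.

If the sketch is mergeable, the operators $\Delta_x$ commute with each other, and hence with the semigroup. Then $a_x=a_x(u)$ does not depend on $u$. Let $B_x=\int_0^tdu/G_x(u)$. By Cauchy--Schwarz and \eqref{eq:var},
\[
D^2\le\Big(\sum_x\mu_xa_x^2B_x\Big)\Big(\sum_x\frac{\mu_x}{B_x}\Big)\le\var[f(S(t))]\;\frac1{t^2}\sum_x\mu_xj_{G_x}(t)\ .\qedhere
\]
\end{proof}

\subsection{Duplicate-insensitive sketches}

Fix $0<t_0<t_1$. We write $\langle f\rangle=\int_{t_0}^{t_1}f(t)\,dt/t$. Let $w(t)=tp(t)$, so that $\langle w\rangle$ is the expected number of state changes during $[t_0,t_1]$. Lemma~\ref{lem:entropy} gives $w\le\bar H$.

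\begin{theorem}\label{thm:general}
Every duplicate-insensitive sketch satisfies
\[
\langle J^*\rangle\le2\langle w\rangle+\bar H\qquad\text{and}\qquad\langle w\rangle\le\frac6{\pi^2}\langle H\rangle+\bar H\ .
\]
\end{theorem}

\begin{proof}
By Cauchy--Schwarz, $(t^2/2)^2\le\int_0^tdu/p(u)\cdot\int_0^tu^2p(u)\,du$. So Lemma~\ref{lem:fisher} gives $J^*(t)\le4t^{-2}\int_0^tu\,w(u)\,du$. Exchanging the order of integration,
\[
\langle J^*\rangle\le\int_0^{t_1}\frac{2u\,w(u)}{\max\{u,t_0\}^2}\,du\le\bar H+2\langle w\rangle\ .
\]

For the second inequality, we expand the logarithm in $\phi_p$ and substitute $u=yt$:
\[
H(t)\ge\sum_{m\ge1}\frac1m\int_0^1y^{m-1}\frac{w(t)^m}{w(yt)^{m-1}}\,dy\ .
\]
The AM--GM inequality gives $w(t)^m/w(yt)^{m-1}\ge m\,w(t)-(m-1)w(yt)$. Also, $\int_{t_0}^{t_1}w(yt)\,dt/t\le\langle w\rangle+\bar H\ln(1/y)$. Therefore
\[
\langle H\rangle\ge\sum_{m\ge1}\frac1m\int_0^1y^{m-1}\Big(\langle w\rangle-(m-1)\bar H\ln\frac1y\Big)dy
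=\sum_{m\ge1}\Big(\frac{\langle w\rangle}{m^2}-\frac{(m-1)\bar H}{m^3}\Big)\ge\frac{\pi^2}6\big(\langle w\rangle-\bar H\big)\ .\qedhere
\]
\end{proof}

\subsection{Mergeable sketches}

The constant $\pi^2/6$ above corresponds to functions $G_x$ that decay like $1/t$. Mergeability forces exponential decay. Let $\sigma_x=\int_0^\infty G_x$.

\begin{lemma}\label{lem:nbu}
In a mergeable sketch, $G_x(u+v)\le G_x(u)G_x(v)$ for all $u,v\ge0$. Consequently,
\begin{equation}\label{eq:nbu}
\int_v^\infty G_x\le\sigma_xG_x(v)\ ,\qquad G_x(v)\ge1-\frac v{\sigma_x}\ ,\qquad\int_v^\infty G_x\le\sigma_xe^{-v/\sigma_x}\ .
\end{equation}
\end{lemma}

\begin{proof}
The elements that arrive in $[0,u]$ and in $(u,u+v]$ form two independent batches. The state $S(u+v)$ is obtained by processing the batches in either order. By \eqref{eq:free}, if $x$ is free in $S(u+v)$, then it is free in the sketch of each batch alone. This proves the product bound.

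Integrating it over $u$ gives the first inequality in \eqref{eq:nbu}. The second follows because $\sigma_x\le v+\int_v^\infty G_x$. The first also says that $e^{v/\sigma_x}\int_v^\infty G_x$ is non-increasing in $v$, which gives the third.
\end{proof}

Let $\cG$ be the class of non-increasing functions $G:(0,\infty)\to[0,1]$ with $\int_0^\infty G=1$ and $\int_v^\infty G\le e^{-v}$ for all $v\ge0$. By Lemma~\ref{lem:nbu}, the function $t\mapsto G_x(\sigma_xt)$ belongs to $\cG$. Define
\[
\Phi(G)=\int_0^\infty\phi_G(t)\frac{dt}t\ ,\qquad\Psi(G)=\int_0^\infty j_G(t)\frac{dt}t\ .
\]
For $G(t)=e^{-t}$ we have $\Phi=C$ by \eqref{eq:C}, and $\Psi=\int_0^\infty t\,dt/(e^t-1)=\pi^2/6$. These are the integrated entropy and Fisher information of one PCSA cell. The key step is that they are extremal in $\cG$.

\begin{lemma}\label{lem:extremal}
For all $G\in\cG$ and $0\le c\le3/2$, we have $\Phi(G)-c\Psi(G)\ge C-c\pi^2/6$.
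\end{lemma}

\begin{proof}
Since $\int_0^vG\ge1-e^{-v}$, we have $G(0+)=1$. So, almost everywhere, $G(t)=\Pr[T>t]$ for a positive random variable $T$ with mean $1$. Let $Z$ be exponential with mean $1$. We use the standard characterization of the convex order \cite[Theorem 3.A.1]{SS07}: equal means and $\int_v^\infty\Pr[T>t]\,dt\le\int_v^\infty\Pr[Z>t]\,dt$ for all $v$ imply that
\begin{equation}\label{eq:cx}
\E[\Theta(T)]\ge\E[\Theta(Z)]
\end{equation}
for every concave $\Theta$ for which the expectations exist. In particular, $T$ has a finite second moment. We will bound $\Phi-c\Psi$ from below by an expression of this form, with equality for $Z$.

The function $\chi(z)=z/(e^z-1)$ takes values in $(0,1]$ for $z\ge0$. It is convex, because $\chi(z)+z/2=(z/2)\coth(z/2)$ and $(y\coth y)''=2(y\coth y-1)/\sinh^2y\ge0$.

\smallskip\noindent\emph{Bounding $\Phi$.}
For $u<t$, the tangent to $-\ln(1-r)$ at $r=e^{-(t-u)}$ gives
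\[
G(u)\ln\frac1{1-G(t)/G(u)}\ge G(u)\psi(t-u)+G(t)-\frac{G(u)-G(t)}{e^{t-u}-1}\ ,
\]
with equality when $G(t)=e^{-t}$. We integrate against $du\,dt/t$ over $0<u<t$ and apply Tonelli's theorem to each of the three terms. This yields
\begin{equation}\label{eq:Phi}
\Phi(G)\ge\E\Big[\int_0^\infty\psi(z)\ln\Big(1+\frac Tz\Big)dz+T-V_1(T)\Big]\ ,
\end{equation}
where
\[
V_1(y)=\int_0^y\!\int_y^\infty\frac{dt\,du}{t\,(e^{t-u}-1)}=\int_0^1\!\int_1^\infty\chi\big(y(t-u)\big)\frac{dt\,du}{t\,(t-u)}\ .
\]
The second expression shows that $V_1$ is convex and bounded.

\smallskip\noindent\emph{Bounding $\Psi$.}
By Cauchy--Schwarz, $j_G(t)\le t^2(e^t-1)^{-2}\int_0^te^{2u}G(u)\,du$, again with equality when $G(t)=e^{-t}$. With $\rho(t)=t/(1-e^{-t})^2$, this gives
\[
\Psi(G)\le\int_0^\infty G(u)\int_0^\infty e^{-2z}\rho(u+z)\,dz\,du\ .
\]
The function $t\rho(t)=(t+\chi(t))^2$ is convex and equals $1$ at $t=0$. Hence $\rho_1(t)=\rho(t)-1/t$ is non-decreasing. It is also $O(1+t)$. We obtain
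\begin{equation}\label{eq:Psi}
\Psi(G)\le\E\Big[\int_0^\infty e^{-2z}\ln\Big(1+\frac Tz\Big)dz+V_2(T)\Big]\ ,
\end{equation}
where $V_2(y)=\int_0^y\int_0^\infty e^{-2z}\rho_1(u+z)\,dz\,du$ is convex.

\smallskip\noindent\emph{Combining the bounds.}
By \eqref{eq:Phi} and \eqref{eq:Psi}, $\Phi(G)-c\Psi(G)\ge\E[\Theta(T)]$ for
\[
\Theta(y)=y+\int_0^\infty\big(\psi(z)-ce^{-2z}\big)\ln\Big(1+\frac yz\Big)dz-V_1(y)-cV_2(y)\ .
\]
Since $\psi(z)\ge e^{-z}+\frac12e^{-2z}\ge ce^{-2z}$, the function $\Theta$ is concave. It is $O(1+y^2)$, so \eqref{eq:cx} applies. Both \eqref{eq:Phi} and \eqref{eq:Psi} are equalities for $Z$, and thus $\E[\Theta(Z)]=C-c\pi^2/6$.
\end{proof}

Let $c_*=6C/\pi^2=1.372\ldots$ Taking $c=0$ and $c=c_*$, we get
\begin{equation}\label{eq:max}
\Phi(G)\ge\max\{C,\ c_*\Psi(G)\}\qquad\text{for all }G\in\cG\ .
\end{equation}
To work with a bounded range of cardinalities, we need a truncated form of this inequality.

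\begin{lemma}\label{lem:trunc}
For every $\delta>0$ there is a $\kappa>1$ such that all $G\in\cG$ satisfy
\[
\max\{C,\ c_*\Psi(G)\}\le(1+\delta)\int_{1/\kappa}^\kappa\phi_G(t)\frac{dt}t\ .
\]
\end{lemma}

\begin{proof}
Otherwise there is a counterexample $G^{(\kappa)}$ for each $\kappa=2,3,\ldots$ By Helly's theorem, a subsequence converges pointwise to a non-increasing function $G$. We take limits along this subsequence. Every function in $\cG$ is bounded by $e^{1-t}$, so $G\in\cG$ by dominated convergence.

The integrand of $\phi_G$ is a nonnegative, lower semicontinuous function of $(G(u),G(t))$. By Fatou's lemma, $\Phi(G)$ is at most the lower limit of the truncated integrals. Fatou's lemma also gives $\limsup j_{G^{(\kappa)}}(t)\le j_G(t)$ for each $t$. By \eqref{eq:jbound} these functions are dominated by $2te^{1-t/2}$, so $\limsup\Psi(G^{(\kappa)})\le\Psi(G)<\infty$. It follows that $(1+\delta)\Phi(G)\le\max\{C,c_*\Psi(G)\}$, which contradicts \eqref{eq:max}.
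\end{proof}

We can now compare entropy with Fisher information for an arbitrary mergeable sketch. The first inequality below is the Fisher--Shannon bound that was proved in \cite{PW21} for linearizable sketches.

\begin{theorem}\label{thm:merge}
For every $\delta>0$ there is a constant $K_\delta$ such that every mergeable sketch satisfies, for all $0<t_0<t_1$,
\[
\langle J\rangle\le(1+\delta)\frac{\pi^2}{6C}\langle H\rangle+K_\delta\bar H\qquad\text{and}\qquad
\langle J^*\rangle\le(1+\delta)\frac2C\langle H\rangle+K_\delta\bar H\ .
\]
\end{theorem}

\begin{proof}
Take $\kappa$ from Lemma~\ref{lem:trunc}. Let $R_x=\int_{t_0}^{t_1}G_x$. Then $\langle w\rangle=\sum_x\mu_xR_x$, and $\langle J\rangle\le\sum_x\mu_x\langle j_{G_x}\rangle$ by Lemma~\ref{lem:fisher}. We bound these two sums according to the size of $\sigma_x$.

Suppose that $\kappa t_0\le\sigma_x\le t_1/\kappa$. For $G(t)=G_x(\sigma_xt)$ we have $\phi_{G_x}(t)=\sigma_x\phi_G(t/\sigma_x)$ and $j_{G_x}(t)=\sigma_xj_G(t/\sigma_x)$. Since $[\sigma_x/\kappa,\kappa\sigma_x]\subseteq[t_0,t_1]$ and $R_x\le\sigma_x$, Lemma~\ref{lem:trunc} gives
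\[
\max\{CR_x,\ c_*\langle j_{G_x}\rangle\}\le(1+\delta)\langle\phi_{G_x}\rangle\ .
\]
By Lemma~\ref{lem:entropy}, the right-hand sides, weighted by $\mu_x$, add up to at most $(1+\delta)\langle H\rangle$.

Suppose that $\sigma_x>t_1/\kappa$. By \eqref{eq:nbu}, $G_x(v)\ge1/2$ at $v=t_1/(2\kappa)$. These values $x$ therefore have total measure at most $2p(v)\le2\bar H/v=4\kappa\bar H/t_1$. By \eqref{eq:jbound}, both $R_x$ and $\langle j_{G_x}\rangle$ are at most $t_1$. The contribution to each sum is at most $4\kappa\bar H$.

Suppose that $\sigma_x<\kappa t_0$. By \eqref{eq:jbound} and \eqref{eq:nbu}, both $R_x$ and $\langle j_{G_x}\rangle$ are at most $4\int_{t_0/2}^\infty G_x\le4\kappa t_0G_x(t_0/2)$. The contribution to each sum is at most $4\kappa t_0\,p(t_0/2)\le8\kappa\bar H$.

Every $x$ falls under at least one case, so
\[
\langle J\rangle\le\frac{1+\delta}{c_*}\langle H\rangle+12\kappa\bar H\ ,\qquad
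\langle w\rangle\le\frac{1+\delta}C\langle H\rangle+12\kappa\bar H\ .
\]
The first inequality of Theorem~\ref{thm:general} completes the proof, with $K_\delta=24\kappa+1$.
\end{proof}

\subsection{From Fisher information to estimation error}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix $A\ge2$ and $d>0$, and let $t_0=An_0$ and $t_1=e^dt_0$. Far enough along the sequence, $2t_1\le N$. We clip the estimator to $[0,2t_1]$, which does not increase its error for $n\le2t_1$.

At a time $t\in[t_0,t_1]$, the number $n$ of elements is Poisson with mean $t$. It lies in $[n_0,2t_1]$ except with probability $e^{-\Omega(t_0)}$. Since $t_1=O(t_0)$ and $t_0\to\infty$, the exceptional event contributes $o(1)$ to $\E[(\hat n-n)^2]$. Using $t\ge A\varepsilon^{-2}$, we eventually have, for all $t\in[t_0,t_1]$,
\[
\E[(\hat n-t)^2]^{1/2}\le\varepsilon\sqrt{t^2+t}+\sqrt t+o(1)\le\varepsilon't\ ,\qquad\text{where }\varepsilon'=(1+2/\sqrt A)\,\varepsilon\ .
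\]

Let $\tilde J=J^*$ in cases (i) and (ii), and $\tilde J=J$ in case (iii). Let $m(t)=\E[\hat n]/t$. Then $|m(t)-1|\le\varepsilon'$ and $\var[\hat n]\le(\varepsilon't)^2$, so \eqref{eq:CR} gives $m(t)+tm'(t)\le\varepsilon'\tilde J(t)^{1/2}$. We integrate against $dt/t$ and apply Cauchy--Schwarz:
\begin{equation}\label{eq:need}
(1-\varepsilon')d-2\varepsilon'\le\varepsilon'\big(d\,\langle\tilde J\rangle\big)^{1/2}\ .
\end{equation}

The expected code length of $S(t)$ is at most $b$ for every $t$, so $\bar H\le b\ln2$. Theorems~\ref{thm:general} and~\ref{thm:merge} give $\langle\tilde J\rangle\le(\beta d+K')\,b\ln2$, where $K'$ depends only on $\delta$, and $\beta$ equals
\[
\frac{12}{\pi^2}\ ,\qquad(1+\delta)\frac2C\ ,\qquad(1+\delta)\frac{\pi^2}{6C}
\]
in cases (i), (ii), and (iii), respectively. Combining this with \eqref{eq:need},
\[
\liminf b\varepsilon^2\ge\frac d{(1+2/\sqrt A)^2(\beta d+K')\ln2}\ .
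\]
We let $A$ and $d$ tend to infinity, then let $\delta\to0$, and recall that $C=H_0\ln2$.
\end{proof}

\subsection*{Conclusion}

For mergeable sketches, the limiting memory-variance product is now known exactly. It is $H_0/I_0$ when only the state is available and $H_0/2$ when the history is available, and HIP attains the latter. On a single stream, HIP does strictly better with a sketch that refines its cells over time.

The optimal constant for duplicate-insensitive sketches remains open. We have placed it between $\pi^2/(12\ln2)$ and $1.57$, and we do not claim that either end is tight. Our lower bounds do not cover algorithms whose state may change on a duplicate. The analysis of the new counter is asymptotic, and we have not addressed its update time.

\begin{thebibliography}{99}

\bibitem{BGL14}
D.~Bakry, I.~Gentil, and M.~Ledoux.
{\em Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

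\bibitem{BP75}
R.~E. Barlow and F.~Proschan.
{\em Statistical Theory of Reliability and Life Testing}. Holt, Rinehart and Winston, 1975.

\bibitem{CCSN11}
A.~Chen, J.~Cao, L.~Shepp, and T.~Nguyen.
Distinct counting with a self-learning bitmap.
{\em J. Amer. Statist. Assoc.}, 106, 2011.

\bibitem{Cohen97}
E.~Cohen.
Size-estimation framework with applications to transitive closure and reachability.
{\em J. Comput. System Sci.}, 55:441--453, 1997.

\bibitem{Cohen15}
E.~Cohen.
All-distances sketches, revisited: HIP estimators for massive graphs analysis.
In {\em PODS}, 2014. Full version in {\em IEEE Trans. Knowl. Data Eng.}, 2015. arXiv:1306.3284.

\bibitem{HLL}
P.~Flajolet, E.~Fusy, O.~Gandouet, and F.~Meunier.
HyperLogLog: The analysis of a near-optimal cardinality estimation algorithm.
In {\em AofA}, 2007.

\bibitem{FM85}
P.~Flajolet and G.~N. Martin.
Probabilistic counting algorithms for data base applications.
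{\em J. Comput. System Sci.}, 31:182--209, 1985.

\bibitem{IW03}
P.~Indyk and D.~Woodruff.
Tight lower bounds for the distinct elements problem.
In {\em FOCS}, 2003.

\bibitem{JWY26}
B.~Jiang, X.~Wang, and T.~Yao.
Fixed-capacity limits of linearizable mergeable cardinality sketches: Tight bounds and CapPCSA.
arXiv:2611.40912, 2026.

\bibitem{Lang17}
K.~J. Lang.
Back to the future: An even more nearly optimal cardinality estimation algorithm.
arXiv:1708.06839, 2017.

\bibitem{LP13}
S.~Lovett and E.~Porat.
A space lower bound for dynamic approximate membership data structures.
{\em SIAM J. Comput.}, 42, 2013.

\bibitem{PW21}
S.~Pettie and D.~Wang.
Information theoretic limits of cardinality estimation: Fisher meets Shannon.
In {\em STOC}, pages 556--569, 2021. arXiv:2007.08051.

\bibitem{PWY21}
S.~Pettie, D.~Wang, and L.~Yin.
Non-mergeable sketching for cardinality estimation.
In {\em ICALP}, 2021. arXiv:2008.08739.

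\bibitem{ST22}
M.~Schulte and V.~Trapp.
Lower bounds for variances of Poisson functionals.
arXiv:2212.11896, 2022.

\bibitem{SS07}
M.~Shaked and J.~G. Shanthikumar.
{\em Stochastic Orders}. Springer, 2007.

\bibitem{Ting14}
D.~Ting.
Streamed approximate counting of distinct elements: Beating optimal batch methods.
In {\em KDD}, 2014.

\end{thebibliography}

\appendix[Proof of Lemma~\ref{lem:gamma}]

Let
\[
g(z)=\frac{h(e^{-z})}z=e^{-z}+\frac{1-e^{-z}}z\,\psi(z)\ ,
\]
so that $\int_0^\infty g=C<2.2578$. Put $\lambda=\alpha/100=0.029957\ldots$ and $X=\ln100$. Substituting $\alpha+100z$ for $z$ in the second phase gives
\begin{equation}\label{eq:Gamma}
\Gamma=\int_0^\alpha g+5\int_0^Xg+h(\tfrac1{20})\ln\Big(1+\frac X\lambda\Big)-5\lambda W\ ,\qquad W=\int_0^X\frac{g(z)}{z+\lambda}\,dz\ .
\end{equation}

Since $\psi(z)\ge e^{-z}$, we have $g(z)\ge e^{-z}(1+(1-e^{-v})/z)$ for $z\ge v$. By Jensen's inequality,
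\[
\int_v^\infty g\ge e^{-v}\Big(1+\frac{1-e^{-v}}{v+1}\Big)\ .
\]
The right-hand side exceeds $0.0618$ at $v=\alpha$ and $0.0117$ at $v=X$. So the first two terms of \eqref{eq:Gamma} add up to at most $6\cdot2.2578-0.0618-0.0585=13.4265$. The third term is at most $0.19852\cdot5.0417<1.001$.

It remains to bound $W$ from below. By \eqref{eq:C}, $g(z)=\int_0^1e^{-zy}\psi(z(1-y))\,dy$. This is a positive mixture of decreasing exponentials, so $g$ is convex and decreasing. Consider the interval on which $1+z/\lambda$ runs from $y$ to $y'$. On this interval the measure $dz/(z+\lambda)$ has mass $m=\ln(y'/y)$ and barycenter $\bar z=\lambda((y'-y)/m-1)$. By Jensen's inequality, the interval contributes at least $m\,g(\bar z)$ to $W$. We use the following nine intervals, which lie in $[0,X]$ because $127\lambda<X$.

\begin{center}
\begin{tabular}{c|ccccccccc}
$y$ & 1 & 1.1 & 1.4 & 2 & 4 & 8 & 16 & 32 & 64\\
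$y'$ & 1.1 & 1.4 & 2 & 4 & 8 & 16 & 32 & 64 & 128\\ \hline
$m\ge$ & 0.0953 & 0.2411 & 0.3566 & 0.6931 & 0.6931 & 0.6931 & 0.6931 & 0.6931 & 0.6931\\
$\bar z\le$ & 0.00148 & 0.00731 & 0.0205 & 0.0565 & 0.143 & 0.316 & 0.662 & 1.354 & 2.737\\
$g(\bar z)\ge$ & 7.50 & 5.89 & 4.83 & 3.76 & 2.74 & 1.84 & 1.04 & 0.42 & 0.08
\end{tabular}
\end{center}

The contributions add up to more than $10.7$, so $5\lambda W>1.602$. Therefore
\[
\Gamma<13.4265+1.001-1.602<12.83\ ,
\]
and $12.83/(11.8\ln2)=1.5686\ldots<1.569$. \qed

\end{document}
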